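\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\detp}{\operatorname{det}_{+}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}

\begin{document}

\title[Volume Estimates for High Codimension Minimal Submanifolds]{Sharp Volume Estimates for High Codimension Minimal Submanifolds of Constant Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed minimal submanifolds of the unit sphere which have dimension $n\geq 3$, arbitrary codimension and constant scalar curvature. We prove that such a submanifold is totally geodesic or has more than $\sqrt 2$ times the volume of a great sphere, and this constant is optimal. When $n$ is even or $n=3$, the least volume in the non-totally geodesic case is attained precisely by the balanced Clifford hypersurface. In the remaining dimensions we obtain the Clifford bound up to a relative error of $1/(3n(n^2-1))$. The same method gives the optimal lower bound $\sqrt2$ for the entropy of nonflat self-shrinkers whose second fundamental form has constant length, again in every codimension.
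\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $n$-manifold and let
\[F:M\to \Sph^{n+k}\]
be a minimal immersion into the unit sphere. We write $A$ for its second fundamental form, $|M|$ for its volume, and $\sigma_n$ for the volume of $\Sph^n$. The ratio $|M|/\sigma_n$ is the density of the minimal cone over $M$. It is at least one, with equality only for a great sphere. A basic problem, which measures how mild a singularity of a minimal variety can be, is to find the next smallest value. The natural candidates are the Clifford hypersurfaces
\[C_{p,n-p}:=\Sph^p\Big(\sqrt{\tfrac pn}\Big)\times \Sph^{n-p}\Big(\sqrt{\tfrac{n-p}n}\Big)\subset \Sph^{n+1}.\]
The smallest of these is the balanced one, with $p=\lfloor n/2\rfloor$, which we denote by $C_n$. As $n\to\infty$ we have $|C_n|/\sigma_n\to\sqrt2$.

In codimension one, Solomon and Yau conjectured that $C_n$ has the least volume after the great sphere. Marques-Neves \cite{MN} proved this for $n=2$. Ilmanen-White \cite{IW} obtained the density bound $\sqrt2$ for topologically nontrivial area-minimising hypercones with an isolated singularity, and a proof of the full conjecture was recently given in \cite{OpenAI}. Much less is known when $k\geq2$, and Ilmanen-White list density bounds in this setting among their open problems. Here the submanifold no longer separates the sphere, so arguments which push it to one side are unavailable. Cheng-Li-Yau \cite{CLY} used the heat kernel to prove a volume gap in every codimension. Later estimates are due to Ding-Ge-Li \cite{DGL}, Ge-Li \cite{GL1,GL2} and Wang-Xie \cite{WX}; the last of these papers compares linearly full immersions with $C_n$ by counting small eigenvalues of the Laplacian. For hypersurfaces of constant scalar curvature, Ge-Li \cite{GL1} found the lower bound $1+(2n^2+4n-1)^{-1}$ for the volume ratio.

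In this paper we treat submanifolds of constant scalar curvature in all codimensions. By the Gauss equation the scalar curvature equals $n(n-1)-|A|^2$, so the hypothesis is that $|A|$ is constant. This class contains every homogeneous minimal submanifold and every minimally immersed Einstein manifold.

\begin{theorem}\label{thm:volume}
Let $F:M\to\Sph^{n+k}$ be a minimal immersion of a closed connected manifold of dimension $n\geq3$. Suppose that the scalar curvature is constant and that $F$ is not totally geodesic. Then
\[|M|>\sqrt2\,\sigma_n .\]
More precisely, if $n$ is even or $n=3$ then
\[|M|\geq |C_n|,\]
with equality if and only if $F$ is an embedding onto a copy of $C_n$ in a great $\Sph^{n+1}$. If $n\geq5$ is odd then
\[|M|\geq\Big(1-\frac1{3n(n^2-1)}\Big)|C_n|.\]
\end{theorem}

The hypersurfaces $C_n$ show that $\sqrt2$ is the best constant independent of the dimension. The restriction $n\geq 3$ is necessary for the Clifford bound, since the Veronese surface has area $6\pi<2\pi^2=|C_2|$. For odd $n\geq5$ our estimate falls short of $|C_n|$, by at most one part in $360$, and we do not identify the minimiser. We also do not settle the problem for variable scalar curvature, although the conclusions hold whenever $|A|^2\geq n$ at every point (Theorem \ref{thm:pointwise}).

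Our method applies equally to the self-shrinkers of mean curvature flow, which we normalise by $H=-x^\perp$. The entropy of a self-shrinker $\Sigma$ is its Gaussian area
\[\lambda(\Sigma)=(2\pi)^{-\frac n2}\int_\Sigma e^{-|x|^2/2}\,d\mu .\]
The round sphere has least entropy among closed self-shrinking hypersurfaces by Colding-Ilmanen-Minicozzi-White \cite{CIMW}, and among self-shrinking two-spheres of any codimension by Wang \cite{Wang}. We obtain an estimate valid in every dimension and codimension:

\begin{theorem}\label{thm:shrinker}
Every connected, properly immersed $n$-dimensional self-shrinker $\Sigma$ in $\R^{n+k}$ satisfies
\[(2\pi)^{-\frac n2}\int_\Sigma\frac{e^{-|x|^2/2}}{\sqrt{1+\min\{|A|^2,1\}}}\,d\mu\geq1 .\]
If $|A|$ is a nonzero constant then $\lambda(\Sigma)\geq\sqrt2$, and no larger constant is valid in all dimensions.
\end{theorem}

The argument is organised as follows. In Section \ref{sec:cover} we cover the ambient space by normal vectors. This bounds the volume from below in terms of a Gaussian average $J(A)$ of determinants, and the task is to find the maximum of $J$. Estimating one normal direction at a time loses the sharp constant in general, because the worst shape operator depends on the length of the normal vector. In Section \ref{sec:two} we instead estimate the determinants of two normal vectors together, and apply the Pr\'ekopa-Leindler inequality. In Section \ref{sec:volume} we evaluate the resulting bound and prove Theorem \ref{thm:volume}. Section \ref{sec:sing} deals with cones and self-shrinkers, and contains the proof of Theorem \ref{thm:shrinker}.

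\section{The covering inequality}\label{sec:cover}

By including $\Sph^{n+k}$ in a larger sphere we may assume $k\geq2$. At a point of $M$, an orthonormal basis $\{\nu_\alpha\}$ of the normal space in $\Sph^{n+k}$ identifies $A$ with a $k$-tuple of traceless symmetric matrices $A_\alpha=\langle A,\nu_\alpha\rangle$. We identify normal vectors with points $y\in\R^k$ and write $A_y=\sum_\alpha y_\alpha A_\alpha$. For a symmetric matrix $X$, let $\detp X$ equal $\det X$ if $X$ is positive definite, and zero otherwise. We define
\begin{equation}\label{eq:J}
J(A):=(2\pi)^{-\frac{n+k+1}2}\int_{\R\times\R^k}\detp(y_0I+A_y)\,e^{-(y_0^2+|y|^2)/2}\,dy_0\,dy .
\end{equation}
This is a continuous function of $A$. It does not depend on the choice of orthonormal bases, and is unchanged if we append normal directions with $A_\alpha=0$.

\subsection{Covering by normal vectors}
The next lemma is a Gaussian form of a classical argument, which goes back to Chern-Lashof \cite{ChernLashof} and Heintze-Karcher \cite{HK} (see also Brendle \cite{Brendle}).

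\begin{lemma}\label{lem:cover}
There holds $\int_M J(A)\,d\mu\geq1$.
\end{lemma}

\begin{proof}
For $x\in M$, $y_0\in\R$ and a normal vector $y$ at $x$, set
\[\Psi(x,y_0,y):=y_0F(x)-y\in\R^{n+k+1}.\]
Then $|\Psi|^2=y_0^2+|y|^2$. The differential of $\Psi$ maps the fibre directions isometrically onto the orthogonal complement of $T_xM$, and its tangential part on horizontal vectors is $y_0I+A_y$. Hence its Jacobian is $|\det(y_0I+A_y)|$.

Given $v\in\R^{n+k+1}$, let $x$ be a maximum point of $\langle F,v\rangle$. Then $v$ is orthogonal to $T_xM$, so $v=\Psi(x,y_0,y)$ for some $y_0$ and $y$. The Hessian of $\langle F,v\rangle$ at $x$ is $-(y_0I+A_y)$, and it is nonpositive. Thus $\Psi$ maps the set $\{y_0I+A_y\geq0\}$ onto $\R^{n+k+1}$. The claim follows by applying the area formula to the standard Gaussian density.
\end{proof}

\begin{lemma}\label{lem:monotone}
If $A\neq0$ then $s\mapsto J(sA)$ is strictly decreasing on $[0,\infty)$.
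\end{lemma}

\begin{proof}
Since $A_y$ is traceless, only $y_0>0$ contributes to \eqref{eq:J}. If $A_y\neq0$, the function $\log\det(y_0I+sA_y)$ is strictly concave on the interval of $s$ where the matrix is positive definite, and its derivative vanishes at $s=0$. So the integrand is nonincreasing for $s\geq0$, and strictly decreasing while it is positive. For each $s$ it is positive on a nonempty open set.
\end{proof}

\subsection{The Clifford volumes}
For real $p>0$ let $\sigma_p:=2\pi^{\frac{p+1}2}/\Gamma(\frac{p+1}2)$, so that
\begin{equation}\label{eq:sigma}
(2\pi)^{-\frac{p+1}2}\int_0^\infty r^pe^{-r^2/2}\,dr=\frac1{\sigma_p}.
\end{equation}
For real $0<p<n$ we set
\[V(p):=\sigma_p\sigma_{n-p}\Big(\frac pn\Big)^{\frac p2}\Big(\frac{n-p}n\Big)^{\frac{n-p}2},\]
which equals $|C_{p,n-p}|$ when $p$ is an integer. Writing $\kappa=\sqrt{(n-p)/p}$, we have
\begin{equation}\label{eq:Clifford}
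(2\pi)^{-\frac{n+2}2}\int_{\R^2}(y_0+\kappa y_1)_+^p\,(y_0-\kappa^{-1}y_1)_+^{n-p}\,e^{-(y_0^2+y_1^2)/2}\,dy_0\,dy_1=\frac1{V(p)} .
\end{equation}
Indeed, $\sqrt{p/n}\,(y_0+\kappa y_1)$ and $\sqrt{(n-p)/n}\,(y_0-\kappa^{-1}y_1)$ are orthonormal coordinates on $\R^2$, and we can apply \eqref{eq:sigma} to each. In particular Lemma \ref{lem:cover} is an equality for every Clifford hypersurface. For $p=n/2$ we pass to polar coordinates $(r,t)$ in \eqref{eq:Clifford} and substitute $q=\cos2t$ to get
\begin{equation}\label{eq:balanced}
\frac{\sigma_{n+1}}{V(n/2)}=2\int_0^{\pi/4}(\cos2t)^{\frac n2}\,dt=\int_0^1\frac{q^{\frac n2}}{\sqrt{1-q^2}}\,dq .
\end{equation}

These volumes can be expressed through the numbers $d_p:=(p/2\pi e)^{p/2}\sigma_p$. For integer $p$ this is the entropy of the shrinking $p$-sphere, computed by Stone \cite{Stone}. Stirling's formula gives $d_p\to\sqrt2$ as $p\to\infty$, and
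\begin{equation}\label{eq:Vd}
\frac{V(p)}{\sigma_n}=\frac{d_p\,d_{n-p}}{d_n}.
\end{equation}

\begin{lemma}\label{lem:V}
The function $V(p)$ is strictly increasing in $|p-n/2|$, and $V(n/2)>\sqrt2\,\sigma_n$. For odd $n\geq3$ there holds
\[V(n/2)\geq\Big(1-\frac1{3n(n^2-1)}\Big)|C_n| .\]
\end{lemma}

\begin{proof}
From $(\log\Gamma)''(x)=\int_0^\infty te^{-xt}(1-e^{-t})^{-1}dt$ we compute
\[\frac{d^2}{dp^2}\log d_p=\frac12\int_0^\infty e^{-ps}\Big(1-\frac s{\sinh s}\Big)ds .\]
Since $0<1-s/\sinh s<s^2/6$, the right-hand side lies strictly between $0$ and $1/(6p^3)$. So $\log d_p$ is strictly convex, and the first claim follows from \eqref{eq:Vd}. A strictly convex function with a finite limit at infinity is strictly decreasing, hence $d_{n/2}^2/d_n>d_{n/2}>\sqrt2$. Finally $\log d_p-1/(12p)$ is concave, so for odd $n$
\[\log\frac{|C_n|}{V(n/2)}\leq\frac1{12}\Big(\frac2{n-1}+\frac2{n+1}-\frac4n\Big)=\frac1{3n(n^2-1)} .\qedhere\]
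\end{proof}

\section{A two-point inequality}\label{sec:two}

We now bound $J(A)$ by a one-dimensional integral. If $X_+$ and $X_-$ are positive definite then their product has positive eigenvalues, so the arithmetic-geometric mean inequality gives
\begin{equation}\label{eq:AMGM}
(\det X_+\det X_-)^{\frac1n}\leq\frac1n\tr(X_+X_-).
\end{equation}
For the matrices in \eqref{eq:J}, the right-hand side depends on $A$ only through the inner products $\tr(A_\alpha A_\beta)$. To pass from products to integrals we use the following lemma.

\begin{lemma}\label{lem:PL}
Let $f$ and $h$ be nonnegative integrable functions on $\R^k$ such that
\[f(v+u)\,f(v-u)\leq h(u)^2\qquad\text{for all }u,v\in\R^k .\]
Then $\int f\leq\int h$.
\end{lemma}

\begin{proof}
The Pr\'ekopa-Leindler inequality (see \cite{Gardner}) states that if nonnegative integrable functions satisfy $f_1(a)f_2(a')\leq h(\frac{a+a'}2)^2$ for all $a$ and $a'$, then $\int f_1\int f_2\leq(\int h)^2$. We apply it with $f_1(a)=f(a)$ and $f_2(a')=f(-a')$.
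\end{proof}

This way of using the Pr\'ekopa-Leindler inequality is familiar from Maurey's work on deviation inequalities \cite{Maurey}, and is closely related to the functional Santal\'o inequality \cite{AKM}.

Suppose now that $|A|^2=n$. As in Lu \cite{Lu}, we diagonalise the Gram matrix of the shape operators and single out its second eigenvalue. That is, we choose the normal basis so that
\begin{equation}\label{eq:g}
\tr(A_\alpha A_\beta)=n\,g_\alpha\delta_{\alpha\beta},\qquad g_1\geq g_2\geq\dots\geq g_k\geq0,\qquad\sum_\alpha g_\alpha=1,
\end{equation}
and put $b:=g_2\in[0,\frac12]$. Thus $b=0$ exactly when $A$ takes values in a single normal line. For $0<q<1$ we define
\[w_b(q):=\begin{cases}\dfrac1{\sqrt8\,q(1-q)}&q<b,\\[3mm]
(1-q)^{-\frac12}\Big(1+q+\dfrac{b(1-b)}q\Big)^{-\frac12}&q\geq b.\end{cases}\]
Note that $w_0(q)=(1-q^2)^{-1/2}$ is the weight appearing in \eqref{eq:balanced}.

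\begin{proposition}\label{prop:reduction}
If $|A|^2=n$ then
\[\sigma_{n+1}J(A)\leq\int_0^1q^{\frac n2}\,w_b(q)\,dq .\]
\end{proposition}

\begin{proof}
The function $\detp(y_0I+A_y)$ is positively homogeneous of degree $n$ and vanishes for $y_0\leq0$. We parametrise the unit hemisphere $\{y_0>0\}$ of $\R^{k+1}$ by
\[y_0=\rho\cos t,\qquad y_1=\rho\sin t,\qquad(y_2,\dots,y_k)=z,\qquad\rho:=\sqrt{1-|z|^2},\]
where $(t,z)$ ranges over the convex symmetric set $\Omega:=\{|t|<\pi/2,\ |z|<1\}\subset\R^k$. The surface measure is $\rho\sqrt{1+|\nabla\rho|^2}\,dt\,dz=dt\,dz$. Let $f(t,z)$ be the value of $\detp(y_0I+A_y)$ in these coordinates, extended by zero outside $\Omega$.

We write $|z|_g^2:=\sum_{\alpha\geq2}g_\alpha z_\alpha^2$. Let $\theta=\theta(t)$ be the largest number in $[0,1]$ such that
\begin{equation}\label{eq:theta}
q=q(t):=\cos^2t-\theta g_1\sin^2t\geq\theta b ,
\end{equation}
and define
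\[h(t,z):=\big(q\rho^2-\theta|z|_g^2\big)_+^{\frac n2}\]
on $\Omega$, and $h:=0$ elsewhere. We claim that $f$ and $h$ satisfy the hypothesis of Lemma \ref{lem:PL}.

To see this, consider two points $(\tau\pm t,\zeta\pm z)$ at which $f$ is positive. Then $(t,z)\in\Omega$. Let $X_\pm$ and $\rho_\pm$ be the values of $y_0I+A_y$ and $\rho$ at these two points; the symbols $\rho$, $\theta$ and $q$ will refer to $(t,z)$. By \eqref{eq:g} and the addition formulae, $\frac1n\tr(X_+X_-)=P+Q$, where
\begin{align*}
P&:=\rho_+\rho_-(\cos^2t-\sin^2\tau),\\
Q&:=g_1\rho_+\rho_-(\sin^2\tau-\sin^2t)+|\zeta|_g^2-|z|_g^2 .
\end{align*}
So \eqref{eq:AMGM} bounds $(\det X_+\det X_-)^{1/n}$ by $P+Q$. The same quantity is also bounded by $\frac1n\tr X_+\cdot\frac1n\tr X_-=P$. Taking a convex combination of the two bounds,
\begin{align*}
(\det X_+\det X_-)^{\frac1n}&\leq P+\theta Q\\
&=\rho_+\rho_-\big(q-(1-\theta g_1)\sin^2\tau\big)+\theta|\zeta|_g^2-\theta|z|_g^2\\
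&\leq q\rho_+\rho_-+\theta b|\zeta|^2-\theta|z|_g^2 .
\end{align*}
We have $\rho_+\rho_-\leq\frac12(\rho_+^2+\rho_-^2)=\rho^2-|\zeta|^2$. By \eqref{eq:theta} the last line is therefore at most $q\rho^2-\theta|z|_g^2$, which proves the claim.

Lemma \ref{lem:PL} now gives $\int f\leq\int h$. Consequently the integral \eqref{eq:J} does not decrease if we replace the determinant by the homogeneous extension of $h$ of degree $n$. In terms of polar coordinates $(y_0,y_1)=(r\cos t,r\sin t)$ with $|t|<\pi/2$, this extension is
\[(qr^2-c)_+^{\frac n2},\qquad c:=\theta\sum_{\alpha\geq2}g_\alpha y_\alpha^2 .\]
It vanishes where $q=0$. Where $q>0$, a shift in the variable $r^2$ and \eqref{eq:sigma} yield
\[(2\pi)^{-\frac{n+2}2}\int_0^\infty(qr^2-c)_+^{\frac n2}\,e^{-r^2/2}\,r\,dr=\frac{q^{\frac n2}\,e^{-c/(2q)}}{\sigma_{n+1}} .\]
The integrals over $y_2,\dots,y_k$ are then Gaussian, and we arrive at
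\begin{equation}\label{eq:t-integral}
\sigma_{n+1}J(A)\leq2\int_0^{\pi/2}q^{\frac n2}\prod_{\alpha\geq2}\Big(1+\frac{\theta g_\alpha}q\Big)^{-\frac12}dt ,
\end{equation}
with the integrand understood to be zero where $q=0$.

It remains to change variables from $t$ to $q$. On the interval where $\theta=1$, the function $q=1-(1+g_1)\sin^2t$ decreases from $1$ to $b$, and
\[2\,dt=\frac{|dq|}{\sqrt{(1-q)(q+g_1)}} .\]
Since the $g_\alpha$ with $\alpha\neq2$ sum to $1-b$, we can estimate
\[(q+g_1)\prod_{\alpha\geq2}\Big(1+\frac{g_\alpha}q\Big)\geq q\Big(1+\frac bq\Big)\Big(1+\frac{1-b}q\Big)=1+q+\frac{b(1-b)}q .\]
So this interval contributes at most $\int_b^1q^{n/2}w_b\,dq$ to \eqref{eq:t-integral}.

On the remaining interval equality holds in \eqref{eq:theta}. If $b=0$ then $q=0$ there and we are done. If $b>0$, the factor with $\alpha=2$ shows that the product in \eqref{eq:t-integral} is at most $1/\sqrt2$. Solving \eqref{eq:theta} for $\theta$ gives
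\[\frac{1-q}q=\frac{b+g_1}b\tan^2t .\]
Hence $q$ decreases from $b$ to $0$, and logarithmic differentiation gives
\[\frac{|dq|}{q(1-q)}=\frac{2\,dt}{\sin t\cos t}\geq4\,dt .\]
So this interval contributes at most $\int_0^bq^{n/2}w_b\,dq$.
\end{proof}

\section{The volume estimate}\label{sec:volume}

We next show that the bound for $J$ is largest when $b=0$, so that curvature in additional normal directions only improves the volume estimate.

\subsection{Dimensions four and higher}

\begin{proposition}\label{prop:high}
Let $n\geq4$ and $|A|^2=n$. Then $J(A)\leq1/V(n/2)$, and the inequality is strict if $b>0$.
\end{proposition}

\begin{proof}
In view of Proposition \ref{prop:reduction} and \eqref{eq:balanced}, we need to prove
\begin{equation}\label{eq:goal}
\int_0^1q^{\frac n2}(w_b-w_0)\,dq<0\qquad\text{for }0<b\leq\tfrac12 .
\end{equation}
For $q\geq b$ we have $w_b<w_0$. For $q<b$ we have $w_b>w_0$, because $8q^2(1-q)^2\leq\frac12<1-q^2$. It follows that
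\[q^{\frac n2}(w_b-w_0)\leq b^{\frac n2-2}\,q^2(w_b-w_0)\]
for all $q$, so it is enough to treat $n=4$.

For $q\leq\frac12$ there holds $(1-q)^{-1}\leq1+2q$. Using also $w_0\geq1$ and $1/\sqrt8<3/8$, we bound the positive part of the integral by
\begin{equation}\label{eq:loss}
\int_0^bq^2(w_b-w_0)\,dq\leq\int_0^bq\Big(\frac38(1+2q)-q\Big)dq=b\Big(\frac{3b}{16}-\frac{b^2}{12}\Big)\leq\frac{7b}{96}.
\end{equation}
In the last step we used that the bracket is increasing on $[0,\frac12]$.

For the negative part we keep only $q\geq\frac12$. There $w_0-w_b=(1-q)^{-1/2}\varphi(b,q)$, where
\[\varphi(b,q):=\frac12\int_0^{b(1-b)/q}(1+q+s)^{-\frac32}\,ds .\]
This function is decreasing in $q$. It vanishes at $b=0$, and it is concave in $b$, being an increasing concave function of $b(1-b)$. Therefore
\[\varphi(b,q)\geq2b\,\varphi(\tfrac12,1)=2b\Big(\frac1{\sqrt2}-\frac23\Big)>\frac{2b}{25}.\]
Since $\int_{1/2}^1q^2(1-q)^{-1/2}\,dq=43\sqrt2/60>1$, we obtain
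\begin{equation}\label{eq:gain}
\int_b^1q^2(w_0-w_b)\,dq>\frac{2b}{25}.
\end{equation}
As $\frac7{96}<\frac2{25}$, the estimates \eqref{eq:loss} and \eqref{eq:gain} imply \eqref{eq:goal}.
\end{proof}

\subsection{Dimension three}
For $n=3$ the worst shape operator is the same at every length, and a direct argument gives the exact constant.

\begin{proposition}\label{prop:three}
Let $n=3$ and $|A|^2=3$. Then $J(A)\leq1/|C_3|$, and the inequality is strict if $b>0$.
\end{proposition}

\begin{proof}
Fix $y_0>0$. Let $Y$ be a traceless symmetric $3\times3$ matrix, and write $|Y|^2=6s^2$ with $s\geq0$. Then
\[\det(y_0I\pm Y)=y_0^3-3s^2y_0\pm\det Y .\]
These cubics in $y_0$ have only real roots, so $|\det Y|\leq2s^3$. Their larger critical point is $s$, so $y_0I\pm Y$ is positive definite exactly when $y_0>s$ and its determinant is positive. For fixed $s$, the sum
\[\detp(y_0I+Y)+\detp(y_0I-Y)\]
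is therefore an even convex function of $\det Y$. It is largest for $Y=s\diag(2,-1,-1)$, where it equals
\[\phi(s^2):=\begin{cases}2y_0^3-6s^2y_0&s\leq y_0/2,\\ y_0^3-3s^2y_0+2s^3&y_0/2\leq s\leq y_0,\\0&s\geq y_0.\end{cases}\]
The function $\phi$ is continuous, and its derivative with respect to $s^2$ on the three intervals is $-6y_0$, $-3(y_0-s)$ and $0$ respectively. Hence $\phi$ is convex.

By \eqref{eq:g}, the matrix $Y=A_y$ has $s^2=\frac12\sum_\alpha g_\alpha y_\alpha^2$. Jensen's inequality gives
\[\detp(y_0I+A_y)+\detp(y_0I-A_y)\leq\sum_\alpha g_\alpha\,\phi(y_\alpha^2/2).\]
We integrate this over $y_0>0$ and $y\in\R^k$ with the weight and normalisation of \eqref{eq:J}. The left-hand side gives $2J(A)$. By \eqref{eq:Clifford} with $p=1$, each term $\phi(y_\alpha^2/2)$ gives $2/V(1)=2/|C_3|$. If $b>0$, the pointwise inequality is strict when $|y_1|$ is small and $|y_2|$ is large relative to $y_0$, since then only the left-hand side vanishes.
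\end{proof}

\subsection{Volume and rigidity}

\begin{theorem}\label{thm:pointwise}
Let $F:M\to\Sph^{n+k}$ be a minimal immersion of a closed connected manifold of dimension $n\geq3$, with $|A|^2\geq n$ everywhere. Then all the conclusions of Theorem \ref{thm:volume} hold.
\end{theorem}

\begin{proof}
Set $V_*:=V(n/2)$ if $n\geq4$ and $V_*:=|C_3|$ if $n=3$. Lemma \ref{lem:monotone} and Propositions \ref{prop:high} and \ref{prop:three} give
\begin{equation}\label{eq:final}
J(A)\leq J\Big(\frac{\sqrt n}{|A|}A\Big)\leq\frac1{V_*}
\end{equation}
at each point. By Lemma \ref{lem:cover} we conclude that $|M|\geq V_*$. For even $n$ we have $V_*=|C_n|$, and the other stated inequalities follow from Lemma \ref{lem:V}.

Suppose now that $n$ is even or $n=3$, and that $|M|=|C_n|$. Then equality holds throughout \eqref{eq:final} at every point. Hence $|A|^2\equiv n$ and $b\equiv0$, so that $A_1$ is the only nonzero shape operator in the basis \eqref{eq:g}. Simons' identity \cite{Simons,CdCK},
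\[\frac12\Delta|A|^2=|\nabla A|^2+n|A|^2-\sum_{\alpha,\beta}\big(\tr A_\alpha A_\beta\big)^2-\sum_{\alpha,\beta}\big|[A_\alpha,A_\beta]\big|^2,\]
then reduces to $\nabla A=0$. In particular, the normal line containing the image of $A$ is parallel. This line, the tangent space and the position vector therefore span a fixed $(n+2)$-dimensional subspace. So $F$ is a minimal hypersurface of a great $\Sph^{n+1}$ with $|A|^2\equiv n$. By Chern-do Carmo-Kobayashi \cite{CdCK} and Lawson \cite{Lawson}, such an immersion is a covering of some $C_{p,n-p}$. Since $|M|=|C_n|$, Lemma \ref{lem:V} shows that this Clifford hypersurface is balanced and that the covering has degree one. The converse is clear.
\end{proof}

To pass to constant scalar curvature we use the sharp form of Simons' gap theorem, recently established by Ge-Jia-Li.

\begin{theorem}[\cite{GJL}]\label{thm:GJL}
Let $F:M\to\Sph^{n+k}$ be a minimal immersion of a closed connected manifold of dimension $n\geq3$. If $F$ is not totally geodesic then $\max_M|A|^2\geq n$.
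\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
The function $|A|^2$ is constant, so Theorem \ref{thm:GJL} shows that it is at least $n$ everywhere. Theorem \ref{thm:pointwise} therefore applies.
\end{proof}

\begin{remark}
The loss for odd $n\geq5$ occurs in Proposition \ref{prop:reduction}. Inequality \eqref{eq:AMGM} does not detect that the multiplicities of eigenvalues are integers, so it compares $M$ with a formal Clifford product of two spheres of dimension $n/2$.
\end{remark}

\section{Singularity models}\label{sec:sing}

Singularities of minimal varieties are modelled on minimal cones, and those of mean curvature flow on self-shrinkers. Since the cone over $M$ has density $|M|/\sigma_n$ at its vertex, Theorem \ref{thm:volume} has the following consequence.

\begin{corollary}
Consider a nonflat minimal cone of dimension at least four and of any codimension. If its link is smooth, connected and of constant scalar curvature, then its density is greater than $\sqrt2$. In particular this holds if the link is connected and homogeneous.
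\end{corollary}

For self-shrinkers the shape operators are no longer traceless, and the role of $J$ is played by
\[K(A):=(2\pi)^{-\frac k2}\int_{\R^k}\detp(I+A_y)\,e^{-\tr A_y-|y|^2/2}\,dy .\]

\begin{proposition}\label{prop:K}
For any symmetric $n\times n$ matrices $A_1,\dots,A_k$ there holds
\[K(A)\leq\big(1+\min\{|A|^2,1\}\big)^{-\frac12}.\]
\end{proposition}

\begin{proof}
For each real $a$, the function $s\mapsto(1+sa)_+e^{-sa}$ is nonincreasing on $[0,\infty)$. So $K(sA)$ is nonincreasing in $s$, and we may assume $|A|\leq1$. We choose the basis of $\R^k$ so that $\tr(A_\alpha A_\beta)=\gamma_\alpha\delta_{\alpha\beta}$. Then $0\leq\gamma_\alpha\leq1$ and $\sum_\alpha\gamma_\alpha=|A|^2$.

Let $f$ be the integrand in the definition of $K$. If the matrices $X_\pm=I+A_{v\pm u}$ are positive definite, then \eqref{eq:AMGM} implies
\[\det X_+\det X_-\leq\exp\big(\tr(X_+X_-)-n\big)=\exp\Big(2\tr A_v+\sum_\alpha\gamma_\alpha(v_\alpha^2-u_\alpha^2)\Big).\]
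Hence, for all $u$ and $v$,
\begin{align*}
f(v+u)f(v-u)&\leq\exp\Big(-\sum_\alpha(1-\gamma_\alpha)v_\alpha^2-\sum_\alpha(1+\gamma_\alpha)u_\alpha^2\Big)\\
&\leq\exp\Big(-\sum_\alpha(1+\gamma_\alpha)u_\alpha^2\Big).
\end{align*}
Lemma \ref{lem:PL} now gives $K(A)\leq\prod_\alpha(1+\gamma_\alpha)^{-1/2}\leq(1+|A|^2)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shrinker}]
Consider the map $(x,y)\mapsto x-y$ from the normal bundle of $\Sigma$ to $\R^{n+k}$. Its Jacobian is $|\det(I+A_y)|$. By properness, every $v\in\R^{n+k}$ has a nearest point $x$ on $\Sigma$. At this point $y=x-v$ is normal, and the Hessian $I+A_y$ of $\frac12|x-v|^2$ is nonnegative. So the set $\{I+A_y\geq0\}$ is mapped onto $\R^{n+k}$. The equation $H=-x^\perp$ gives
\[|x-y|^2=|x|^2+2\tr A_y+|y|^2 .\]
Applying the area formula to the Gaussian density as in Lemma \ref{lem:cover}, we find
\[1\leq(2\pi)^{-\frac n2}\int_\Sigma K(A)\,e^{-|x|^2/2}\,d\mu .\]
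The first assertion follows from Proposition \ref{prop:K}.

Now suppose that $|A|$ is a nonzero constant. A properly immersed self-shrinker is complete, and has Euclidean volume growth by Ding-Xin \cite{DX}. Cao-Li \cite{CaoLi} proved, in any codimension, that a complete self-shrinker with polynomial volume growth and $|A|^2\leq1$ is a plane or a product $\Sph^m(\sqrt m)\times\R^{n-m}$ with $1\leq m\leq n$. These products have $|A|^2=1$, so in our situation $|A|^2\geq1$. The first assertion then reads $\lambda(\Sigma)\geq\sqrt2$. Finally, the spheres $\Sph^n(\sqrt n)$ have constant $|A|$ and entropy $d_n\to\sqrt2$, so the constant cannot be increased.
\end{proof}

\end{document}
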